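\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
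\newcommand{\calG}{\mathcal{G}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\tJ}{\widetilde{J}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Kap}{\mathrm{Kap}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title[Hadamard convergence for Bertini problems]{Hadamard convergence for Bertini problems over large finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bilu and Howe conjectured that the renormalized zeta functions of spaces of smooth hypersurface sections converge in the Hadamard topology, which would unify the Bertini theorems of Poonen and Vakil--Wood. We prove this in every dimension and characteristic, provided the finite field is sufficiently large. The same holds for closed Taylor conditions, including smoothness of complete intersections. A key ingredient is a new bound for the number of zeroes and poles of a zeta function in terms of a Hilbert function, which we obtain by combining Dwork's method with a derived Brian\c{c}on--Skoda theorem.
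\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We first recall the conjecture and explain what stands in its way. The theorems are stated in section \ref{subsec.results}.

\subsection{Motivation}

\subsubsection{Two Bertini theorems}
Let $X/\bbF_q$ be a smooth projective variety of pure positive dimension, let $\calL$ be an ample line bundle, and let $U_d\subset V_d=H^0(X,\calL^d)$ be the variety of sections with smooth zero scheme. Poonen \cite{Poonen} showed, for $\calL$ very ample, that $\#U_d(\bbF_q)/\#V_d(\bbF_q)$ tends to $\zeta_X(\dim X+1)^{-1}$. Vakil and Wood \cite{VW} showed that $[U_d]/[V_d]$ tends to the inverse of
\[ \zeta_X^{\Kap}(\dim X+1)=\sum_{k\geq0}[\Sym^kX]\,\bbL^{-k(\dim X+1)} \]
in a completed Grothendieck ring of varieties. (See \cite{BH} for a correction in positive characteristic, and for the extension to Taylor conditions.) Point counting is not continuous on this ring, so the first statement does not follow from the second.

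\subsubsection{The Hadamard topology}
Identify a rational function $\prod(1-\alpha t)^{-n_\alpha}$ with the element $a=\sum n_\alpha[\alpha]$ of the group ring $\bbZ[\bbC^\times]$. From now on $[Y]$ denotes the zeta function of $Y/\bbF_q$, viewed in this ring, and $\bbL=[q]$. The \emph{total degree} and the \emph{Hadamard norm} of $a$ are
\[ \|a\|_0=\sum|n_\alpha| \qquad\text{and}\qquad \|a\|_H=\sum|n_\alpha||\alpha|. \]
Infinite sums of finite Hadamard norm correspond to meromorphic functions on $\bbC$, called \emph{Hadamard functions}. Convergence for $\|\cdot\|_H$ implies both the convergence of point counts and the stabilization of zeroes and poles in every disc.

\begin{conjecture*}[Bilu--Howe {\cite[\S11]{BH}}]
As $d\to\infty$, the classes $[U_d]/[V_d]$ converge to $\zeta_X^{\Kap}(\dim X+1)^{-1}$ in the Hadamard norm.
\end{conjecture*}

\subsubsection{Earlier work}
Bilu, Das and Howe \cite{BDH} made this conjecture the model for a general principle, and proved analogs for zero-cycles and toric varieties, in some cases for $q$ large. They list the conjecture as open even for $X=\bbP^n$ with $n>1$. They also leave open whether the Euler products attached to other Taylor conditions are Hadamard functions at all. We know of no earlier proof of the conjecture for any $X$ of dimension at least two, over any finite field.

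Cohomological stabilization for $U_d$ is studied in \cite{Tommasi, Aumonier, DH}. Banerjee \cite{Banerjee} found the leading error term in the motivic theorem for $\bbP^n$ by analyzing Cayley--Bacharach sets, which are central for us as well. These results concern weights $O(d)$. The Hadamard norm involves all weights, and these go up to a multiple of $d^{\dim X}$.

\subsubsection{The difficulty}
The terms of $[U_d]/[V_d]$ with $|\alpha|\geq q^{-w}$ are governed by sections with $O(w)$ marked singular points. Once $w$ is large compared with $d$, these points can impose dependent conditions, and the loci where they do are not understood. The general estimates for total degrees \cite{Bombieri, AS, Katz, WZ} depend on the degrees of the equations, and here they lead to bounds of the shape $d^{O(w)}$. For fixed $q$ such bounds say nothing about the Hadamard norm. We replace $d^{O(w)}$ by $C^w$, with $C$ independent of $d$ and $q$.

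\subsection{Results}\label{subsec.results}

\subsubsection{Smooth hypersurface sections}

\begin{maintheorem}\label{thmA}
Let $X$ be a smooth projective variety of pure positive dimension over a finite field, and let $\calL$ be ample. There is a $q_0$ such that, over every finite extension $\bbF_q$ of the ground field with $q\geq q_0$,
\[ \left\|\frac{[U_d]}{[V_d]}-\zeta_X^{\Kap}(\dim X+1)^{-1}\right\|_H\longrightarrow0 \]
exponentially fast as $d\to\infty$. If $X\subset\bbP^n$ is cut out as a scheme by forms of degree at most $\delta$, and $\calL=\calO(1)$, then $q_0$ depends only on $n$ and $\delta$.
\end{maintheorem}

Thus the conjecture holds for $\bbP^n$ over all but finitely many finite fields. As explained in \cite[\S11]{BH}, it follows that over these fields
\[ Z(U_d,q^{-\dim V_d}t)\big/Z(\mathrm{GL}_{n+1},q^{-(n+1)^2}t)\longrightarrow1 \]
uniformly on compact subsets of $\bbC$.

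\begin{remark}
The conjecture was stated for all $q$, and we do not prove it for $q<q_0$. The restriction enters only when we sum a geometric series, as it does in \cite{EVW} and \cite[\S7]{BDH}. The underlying estimate, Theorem \ref{thmB}(1), holds over every finite field.
\end{remark}

\subsubsection{Taylor conditions}
We encode a section, together with some of its Taylor coefficients, as a tuple of forms. A point $x$ of a finite set $Z\subset\bbP^n(\Fbar)$ is \emph{separated in degree $t$} if some form of degree $t$ vanishes on $Z\setminus\{x\}$ but not at $x$.

\begin{definition}\label{def:problem}
Let $c\geq2$ and $d\geq c$ be integers. A \emph{Bertini problem of degree $d$ and complexity $c$} over $\bbF_q$ consists of:
\begin{itemize}
\item a closed subvariety $X\subset\bbP^n$, where $1\leq n\leq c$;
\item a vector space $V$ of $c$-tuples of forms of degree $d$ on $\bbP^n$;
\item a subset $B\subset X\times\bbA^c$, cut out in $\bbP^n\times\bbA^c$ by bihomogeneous polynomials of degree at most $c$ in each set of variables.
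\end{itemize}
For $x\in X(\Fbar)$, let $V_x\subset\Fbar^c$ be the space of values $f(x)$, for $f\in V\otimes\Fbar$. We require:
\begin{enumerate}
\item[(a)] The $V_x$ all have the same dimension $\rho$, each fiber $B_x$ lies in $V_x$, and $\dim B<\rho$.
\item[(b)] If $x\in Z\subset X(\Fbar)$ is separated in degree $\lfloor d/c\rfloor$, then every element of $V_x$ is the value at $x$ of some $f\in V\otimes\Fbar$ vanishing on $Z\setminus\{x\}$.
\end{enumerate}
\end{definition}

The inequality in (a) is the admissibility condition of \cite{BH}, with no exceptional points. Put
\[ \Sigma_f=\{x\in X: f(x)\in B_x\},\qquad U=\{f\in V:\Sigma_f=\emptyset\}. \]
For a closed point $x$ let $u_x=\#B_x(\kappa(x))/\#\kappa(x)^\rho$. Taken over all finite extensions of $\bbF_q$ at once, the Euler product $\prod_x(1-u_xT^{\deg x})$ defines a series $\sum\calE_kT^k$ with coefficients in $\bbZ[\bbC^\times]$ (see section \ref{sec:ring}). The coefficient $\calE_k$ is supported in $|\alpha|\leq q^{-k}$, so $\calE=\sum_k\calE_k$ makes sense as an infinite formal sum of terms $n_\alpha[\alpha]$. This is the candidate probability.

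\begin{maintheorem}\label{thmB}
For each $c$ there is a constant $C$ such that the following hold for every Bertini problem of degree $d$ and complexity $c$ over every finite field $\bbF_q$.
\begin{enumerate}
\item For every integer $w\geq0$, both $[U]/[V]$ and $\calE$ satisfy
\[ \sum_{|\alpha|\geq q^{-w}}|n_\alpha|\leq C^{w+1}. \]
If $C(w+1)\leq d$, their terms with $|\alpha|\geq q^{-w}$ agree.
\item If $q\geq2C$, then $\calE$ is a Hadamard function, and for $d\geq C$,
\[ \bigl\|[U]/[V]-\calE\bigr\|_H\leq4C^2(C/q)^{\lfloor d/C\rfloor-1}. \]
\end{enumerate}
\end{maintheorem}

In particular, the Euler product of Bucur and Kedlaya \cite{BK} for smooth complete intersections is a Hadamard function for large $q$, and is the Hadamard limit of the corresponding probabilities (Corollary \ref{cor:ci}).

\subsubsection{Zeta functions and Hilbert functions}
Our main tool applies to arbitrary varieties. Here is its simplest form.

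\begin{maintheorem}\label{thmC}
Let $J\subset S=\bbF_q[x_1,\ldots,x_M]$ be generated by any number of forms of degree at most $\delta$, where $\delta\geq1$. Let $Y$ be the affine variety defined by $J$ and $x_1=1$. Then, for an absolute constant $C$,
\[ \|[Y]\|_0\leq C^M\max_{t\leq100M\delta}\dim\,(S/J^{48M})_t. \]
\end{maintheorem}

Replacing $S/J^{48M}$ by $S$ gives a bound of the classical shape $(C\delta)^M$. We need a multigraded and equivariant version, Theorem \ref{thm:hilbert}.

\subsubsection{Method}
A sieve reduces Theorem \ref{thmB} to a bound $C^k$ for the total degree of a sum over configurations of $k$ points. After division by the Euler product, only Cayley--Bacharach configurations contribute, and these lie on many hypersurfaces of low degree. We do not attempt to select such hypersurfaces canonically. Instead, we sum over all nonzero elements of a vector space of them. If that space has dimension $\kappa$, the number of choices is $q^\kappa-1$, which is $p$-adically close to $-1$ whenever $\kappa$ is large. The varieties obtained in this way have small Hilbert functions modulo permutations of the points, and Theorem \ref{thm:hilbert} applies to them.

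\subsection{Questions}
\begin{enumerate}
\item What is the least $q_0$ that works for $\bbP^n$? We have not tried to optimize it.
\item Our estimates concern the Frobenius eigenvalues that survive in the zeta function. Does the bound of Theorem \ref{thmC} hold for the sum of the $\ell$-adic Betti numbers?
\item Does Theorem \ref{thmB} extend to constructible $B$? Our sieve uses that $B$ is closed.
\end{enumerate}

\subsection{Outline}
Section \ref{sec:ring} fixes notation. Section \ref{sec:hilbert} proves Theorem \ref{thmC} and its equivariant form. Section \ref{sec:CB} contains the projective geometry that we need. In section \ref{sec:mobius} we bound the sums over configurations, and in section \ref{sec:sieve} we deduce Theorem \ref{thmB}. Section \ref{sec:applications} gives the applications, including Theorem \ref{thmA}.

The letter $C$ denotes a constant that may change from line to line. It is absolute in section \ref{sec:hilbert}. In sections \ref{sec:mobius} and \ref{sec:sieve}, it and all implied constants depend only on $c$.

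\section{The ring of zeta functions}\label{sec:ring}

\subsection{Ghost coordinates and twisted counts}
Let $p$ be the characteristic, and fix embeddings of $\overline{\bbQ}$ in $\bbC$ and in $\overline{\bbQ}_p$. The \emph{slope} of $\alpha$ is $v_p(\alpha)/v_p(q)$. An element $a=\sum n_\alpha[\alpha]$ of $\calR=\bbZ[\overline{\bbQ}^\times]$ is determined by its \emph{ghost coordinates} $a(m)=\sum n_\alpha\alpha^m$, for $m\geq1$. We often specify $a$ by a formula over $\bbF_q$; it is then understood that $a(m)$ is given by the same formula over $\bbF_{q^m}$. Note that $\|ab\|_0\leq\|a\|_0\|b\|_0$.

Let a finite group $G$ act on a quasi-projective variety $Y$, and let $\chi:G\to\{\pm1\}$ be a character. The $\chi$-isotypic part of the compactly supported cohomology of $Y$ defines an element $[Y,\chi]\in\calR$, with
\[ [Y,\chi](m)=\frac1{|G|}\sum_{g\in G}\chi(g)\,\#\{y\in Y(\Fbar):g\Fr^my=y\}. \]
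This extends additively to $G$-stable constructible sets. It occurs for us in two ways.
\begin{itemize}
\item The coefficients of $t^j$ in $Z(Y/G,t)$ and $Z(Y/G,t)^{-1}$ are $[Y^j,1]$ and $(-1)^j[Y^j,\mathrm{sgn}]$. Here the group is $G\wr\mathfrak S_j$, and $\mathrm{sgn}$ is the sign of $\mathfrak S_j$.
\item For a finite set $Z$ of closed points, put $\mu(Z)=(-1)^{\#Z}$. This is $(-1)^{\deg Z}$ times the sign of Frobenius on $Z(\Fbar)$. Hence a sum of $\mu(Z)$ over a family of configurations of fixed degree is $\pm[Y,\mathrm{sgn}]$, where $Y$ is the corresponding family of ordered configurations.
\end{itemize}

\begin{lemma}\label{lem:ring}\hfill
\begin{enumerate}
\item If $\dim Y\leq D$, then $[Y,\chi]$ is supported on numbers $\alpha$ with $|\alpha|\leq q^D$ and slope in $[0,2D]$.
\item If $a(m)\in q^{Nm}\bbZ$ for all $m$, then $a$ is supported in slopes at least $N$.
\item For fixed $a$ and all large primes $e$, replacing $\bbF_q$ by $\bbF_{q^e}$ does not change $\|a\|_0$.
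\end{enumerate}
\end{lemma}
\begin{proof}
In (1), $\alpha$ is an algebraic integer with $\alpha\overline\alpha=q^j$ for some integer $j\leq2D$, by \cite[\S3.3]{Deligne}. In (2), the rational function $\sum a(m)t^m$ has no pole with $|t|_p<|q|_p^{-N}$. In (3), the map $\alpha\mapsto\alpha^e$ is injective on the support of $a$.
\end{proof}

A nonempty open subset of an affine space over $\Fbar$ has points over $\bbF_{q^e}$ for all large $e$. So by (3), \emph{when bounding a total degree we may assume that general choices made over $\Fbar$ are defined over $\bbF_q$.}

In a Bertini problem, $\bbL^{\rho k}\calE_k$ is the sum of $\mu(Z)$ over configurations of degree $k$ labeled by points of $B$. These form a family of dimension at most $k(\rho-1)$. Thus $\calE_k$ lies in $\calR$ and is supported in $|\alpha|\leq q^{-k}$, as claimed in the introduction.

\section{Total degrees and Hilbert functions}\label{sec:hilbert}

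\subsection{Statement}
Divide the variables of $S=\bbF_q[x_1,\ldots,x_M]$ into \emph{blocks}, and grade $S$ by the degree in each block. In each block choose one \emph{distinguished} variable, and call the others \emph{ordinary}. Attach an integer $\delta_\beta\geq1$ to each block $\beta$. The \emph{size} of a multidegree $D=(D_\beta)$ is $\sum D_\beta/\delta_\beta$. We call $D$ \emph{round} if $D_\beta\in\delta_\beta\bbZ_{\geq0}$ for all $\beta$.

Let $G$ be a group of permutations of the variables that permutes the blocks, preserves the $\delta_\beta$, and preserves the set of distinguished variables. Let $J$ be generated by a $G$-stable set $F_1,\ldots,F_r$ of nonzero multihomogeneous polynomials whose multidegrees have size at most $2$. Let $Y$ be the zero locus of $J$ in the affine space where the distinguished variables equal $1$.

\begin{theorem}\label{thm:hilbert}
Let $D^0\geq0$ be any $G$-invariant multidegree. Suppose that
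\begin{equation}\label{eq:module}
\bigoplus_{D\text{ round, of size }\leq100M}(S/J^{48M})_{D^0+D}\otimes\Fbar
\end{equation}
is generated by $\eta$ elements as an $\Fbar[G]$-module. Then $\|[Y,\chi]\|_0\leq C^M\eta$ for every $\chi:G\to\{\pm1\}$.
\end{theorem}

Theorem \ref{thmC} is the case of one block, with $G=1$ and $D^0=0$. Note that the bound involves neither $r$ nor the size of $D^0$.

Following Bombieri \cite{Bombieri}, we realize the eigenvalues on a $p$-adic Banach complex and bound the part of small slope. The new step is to show that the homology of this part is detected modulo $J^{48M}$, up to a controlled power of $p$. By Lemma \ref{lem:ring}, we may assume that the $\eta$ generators are defined over $\bbF_q$.

\subsection{A complex with Frobenius}
Write $q=p^\nu$, $W=W(\bbF_q)$ and $\tS=W[x_1,\ldots,x_M]$. Lift each $F_j$ by taking Teichm\"uller lifts of its coefficients. The lifts, still denoted $F_j$, are permuted by $G$ and generate an ideal $\tJ$. Let $\varphi$ act on $\tS$ by Frobenius on $W$ and by $x_i\mapsto x_i^p$.

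For an ordinary variable $x$ let $\Omega_x=W[x]\oplus W[x]\,dx$, and declare the first summand odd and the second even. For a distinguished variable let $\Omega_x=xW[x]$, declared even. Put
\[ E=\bigotimes_x\bigl(\Omega_x[1/x]/\Omega_x\bigr),\qquad \check C=\bigotimes_x\bigl(\Omega_x\to\Omega_x[1/x]\bigr), \]
with tensor products over $W$. Then $\check C$ is a resolution of $E$ by flat $\tS$-modules, in homological degrees $0,\ldots,M$. Both are $\bbZ^M$-graded, with $\deg dx=\deg x$, and $G$ acts on both with the Koszul sign rule. We extend $\varphi$ to $E$ by $\varphi(dx)=px^{p-1}dx$.

Let $L$ be the Koszul complex
\[ L=\tS[z_1,\ldots,z_r]\otimes\Lambda(\epsilon_1,\ldots,\epsilon_r),\qquad\partial\epsilon_j=F_j-z_j. \]
Give $z_j$ and $\epsilon_j$ the multidegree of $F_j$, and let $G$ permute them as it permutes the $F_j$. Extend $\varphi$ to a ring endomorphism of $L$ by
\[ \varphi(z_j)=z_j^p+\varphi(F_j)-F_j^p,\qquad\varphi(\epsilon_j)=\frac{F_j^p-z_j^p}{F_j-z_j}\,\epsilon_j. \]
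It commutes with $\partial$ and $G$, and multiplies multidegrees by $p$.

Consider the part $(E\otimes_{\tS}L)_0$ of multidegree zero. For each $u$, the coefficients of $z^u$ form a free $W$-module of finite rank. Set
\[ v_\theta\Bigl(\sum c_uz^u\Bigr)=\inf_u\bigl(v_p(c_u)+\theta|u|\bigr), \]
and let $\calC$ be the completion of $(E\otimes L)_0[1/p]$ for $v_{1/2}$. Since $\varphi(z_j)\equiv z_j^p\pmod p$,
\begin{equation}\label{eq:contract}
v_\theta(\varphi c)\geq v_{2\theta}(c)\qquad(0\leq\theta\leq1/2).
\end{equation}
Taking $\theta=1/2$ shows that $\varphi$ is completely continuous on $\calC$. The operator $\Phi=\varphi^\nu$ is $W$-linear.

\subsection{The trace formula}
We write $\str$ for the trace with signs given by the parity in $E$ plus the homological degree. The following is a variant of the Dwork--Monsky trace formula \cite{Monsky}.

\begin{lemma}\label{lem:trace}
For $g\in G$ and $m\geq1$, the number $\str(g\Phi^m\mid\calC)$ is the number of points of $Y(\Fbar)$ fixed by the corresponding twist of $\Fr^m$.
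\end{lemma}
\begin{proof}
Put $\Theta=g\Phi^m$ and $Q=q^m$. Let $\Xi$ be the set of $W$-algebra maps $\xi:\tS\to W(\Fbar)$ that satisfy $\xi\Theta=\xi$ and are nonzero on the distinguished variables. Let $\tau$ be the number of their restrictions to the distinguished variables. We claim that for $A\in\tS$,
\begin{equation}\label{eq:dwork}
\str(A\Theta\mid E)=\frac1\tau\sum_{\xi\in\Xi}\xi(A),
\end{equation}
where the left side is a finite sum of diagonal entries in the monomial basis.

Suppose first that $M=1$ and $A=x^u$. Both sides vanish unless $Q-1$ divides $u$, so assume that it does. If $x$ is distinguished, both sides are $1$. If $x$ is ordinary, the even part has trace $Q$, and the odd part has trace $0$ for $u=0$ and $1$ for $u>0$. This gives \eqref{eq:dwork}. In general, for a monomial $A$ both sides factor over the cycles of $g$. The supertrace of a tensor product of operators composed with a cyclic permutation is the supertrace of their composite. So a cycle of length $l$ reduces to the case $M=1$, with $Q^l$ in place of $Q$.

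Now let $b$ run over the $\tS$-basis $z^u\epsilon_I$ of $L$, and let $A_b\in\tS$ be the coefficient of $b$ in $\Theta b$. It has multidegree $(Qg-1)\deg b$. Since $Qg-1$ is injective on multidegrees, all nonzero diagonal entries of $A_b\Theta$ on $E$ occur in multidegree $-\deg b$. Moreover, $\xi(A_b)$ is unchanged if we divide each block by the value of its distinguished variable. Hence
\[ \str(\Theta\mid\calC)=\sum_\xi\sum_b(-1)^{|I|}\xi(A_b), \]
where now $\xi$ runs over the elements of $\Xi$ that equal $1$ on the distinguished variables. These are the Teichm\"uller lifts of the twisted fixed points of the ambient affine space.

The inner sum is the supertrace of a completely continuous endomorphism of the Koszul complex of $(\xi(F_j)-z_j)_j$ on the polydisc $|z_j|\leq p^{-1/2}$. If some $\xi(F_j)$ is a unit, this complex is exact. Otherwise it resolves the field of scalars, on which the endomorphism is the identity. So the inner sum is $1$ if $\xi$ reduces to a point of $Y$, and $0$ if not.
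\end{proof}

\subsection{A Brian\c{c}on--Skoda lemma}
Write $L^{(a)}=L/(z)^aL$, a bounded complex of finite free $\tS$-modules. The substitution $z_j\mapsto F_j$, $\epsilon_j\mapsto0$ defines a map $L^{(a)}\to\tS/\tJ^a$.

\begin{lemma}\label{lem:BS}
Let $i\geq0$, $w\geq1$ and $a\geq w+i+M+1$. If a class in $H_i(E\otimes L^{(a)})$ maps to zero in $\Tor_i^{\tS}(E,\tS/\tJ^a)$, then it maps to zero in $H_i(E\otimes L^{(w)})$.
\end{lemma}

The idea of using an exact subcomplex on a blow-up goes back to Lipman and Teissier \cite{LT}. Our proof is modeled on the derived version of Ma, McDonald, R.G. and Schwede \cite{MMRS}. We use Bhatt's theorem \cite[Theorem 1.2]{Bhatt}: if $A$ is a regular noetherian ring and $P\to\operatorname{Spec}A$ is proper and surjective, then $A\to R\Gamma(P,\calO_P)$ splits in the derived category.

\begin{proof}
We may assume $r\geq1$. Let $P$ be the blow-up of $\tJ$, let $\calJ=\tJ\calO_P$, and let $L_P$ be the pullback of $L$. Define a subcomplex $\calG\subset L_P$ by
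\[ \calG_h=(\calJ+(z))^{a-h}\otimes\Lambda^h, \]
where nonpositive powers are the unit ideal. It contains $(z)^aL_P$.

Put $z'_j=z_j-F_j$, so that $\calJ+(z)=\calJ+(z')$. Decompose $\calG$ by the total degree in $z'$ and $\epsilon$. Each summand is a power of $\calJ$ tensored with a strand of the Koszul complex of $z'$. All strands but the zeroth are exact. Hence $L_P/\calG\to\calO_P/\calJ^a$ is a quasi-isomorphism.

Let $\overline\calG$ be the image of $\calG$ in $L_P^{(w)}$. Filter it by the degree in $z$. The graded pieces are the complexes with terms $\calJ^{a-|u|-h}\otimes\Lambda^h$ and differential given by $(F_j)$, for $|u|<w$. Since the $F_j$ generate the invertible sheaf $\calJ$, these are exact in degrees $h\leq a-w$. As $\dim P\leq M+1$, the complex $R\Gamma(P,\overline\calG)$ has homology only in degrees greater than $i$.

Write $\mathsf H(-)=H_i(E\otimes^{\mathbf L}R\Gamma(P,-))$. We have just shown that $\mathsf H(\overline\calG)=0$. Together with Bhatt's theorem and the projection formula, this shows that both maps
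\[ H_i(E\otimes L^{(w)})\to\mathsf H(L_P^{(w)})\to\mathsf H(L_P^{(w)}/\overline\calG) \]
are injective. The given class vanishes in $\mathsf H(\calO_P/\calJ^a)=\mathsf H(L_P/\calG)$, hence in $\mathsf H(L_P^{(w)}/\overline\calG)$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hilbert}}
Put $e_\chi=\sum_g\chi(g)g$. We first bound the module in which the relevant cycles lie.

\begin{lemma}\label{lem:small}
Let $i\leq M$ and $a=48M$. There is a $W[G]$-submodule $N$ of $\check C_i\otimes\tS/\tJ^a$ with the following properties.
\begin{enumerate}
\item The image in $\Tor_i(E,\tS/\tJ^a)$ of any $i$-cycle of $(E\otimes L^{(a)})_0$ is represented by a cycle in $N$.
\item The $W$-module $e_\chi N$ is generated by $C^M\eta$ elements.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E'\subset E$ and $\check C'\subset\check C$ be the sums of those $\bbZ^M$-graded pieces whose degree has negative part of size at most $2(a+i)$. They are stable under $\tS$, and $\check C'$ resolves $E'$. An $i$-cycle of multidegree zero lies in $E'\otimes L^{(a)}$. It therefore lifts to a cycle of multidegree zero in $\check C'\otimes L^{(a)}$. Applying $L^{(a)}\to\tS/\tJ^a$ gives a representative in the image of $(\check C'_i)_0$.

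The module $\check C_i$ is a direct sum of modules $\omega\tS[1/x_\Gamma]$. Here $\Gamma$ is a set of variables, and $\omega$ is the product of all the distinguished variables and some of the $dx$. Take a monomial $\omega x^u\in(\check C'_i)_0$ in this summand. The denominator of $x^u$ has size at most $2(a+i)+M\leq99M$. Round each of its exponents up to a multiple of the relevant $\delta_\beta$. This gives a monomial $x^v$ of round multidegree $D$ and size at most $100M$.

Since $\omega$ has positive degree in every block, $\Gamma$ meets every block. Choose one variable of $\Gamma$ in each block, and let $x^{v'}$ be the monomial in these variables of multidegree $D^0+\deg\omega$. Then
\[ \omega x^u\in\omega x^{-v-v'}\,\tS_{D^0+D}. \]

Let $N$ be the sum of the images of the right-hand sides, over all $(\omega,\Gamma,v,v')$ of this kind. There are at most $C^M$ such quadruples, and $G$ permutes them. Thus $N$ is a quotient of the tensor product of a signed permutation module of rank at most $C^M$ with $\bigoplus_D(\tS/\tJ^a)_{D^0+D}$. By Nakayama's lemma, the latter module has $\eta$ generators over $W[G]$. So $N$ has $C^M\eta$ generators over $W[G]$, and their images under $e_\chi$ generate $e_\chi N$ over $W$.
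\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
We use the theory of completely continuous operators \cite{Serre}. Let $\calC'\subset\calC$ be the finite-dimensional subcomplex on which $\Phi$ has slopes at most $2M$. Equivalently, the $\bbQ_p$-linear operator $\varphi$ has eigenvalues of valuation at most $2M$ there. There is a continuous projector $\pi:\calC\to\calC'$ commuting with $\partial$, $\varphi$ and $G$. Let $H_i$ be the $\chi$-isotypic part of $H_i(\calC')$.

By Lemma \ref{lem:trace}, the rational function attached to $[Y,\chi]$ is the alternating product of the Fredholm determinants of $\Phi$ on the $\chi$-isotypic part of $\calC$. By Lemma \ref{lem:ring}, its slopes are at most $2M$. Therefore
\[ \|[Y,\chi]\|_0\leq\frac1\nu\sum_i\dim_{\bbQ_p}H_i. \]

Fix $i$. Put $M'=\max(M,i)$, $w=40M'$ and $a=48M'$. Let $\Lambda\subset H_i$ consist of the elements of the form $[\pi c]$, where $c\in\calC_i$ is a cycle with $v_{1/2}(c)\geq0$. This is a $\varphi$-stable $\bbZ_p$-lattice. Choose such cycles for a basis of $\Lambda$, and extend linearly to obtain a cycle $c_\lambda$ for each $\lambda\in\Lambda$.

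By \eqref{eq:contract}, $v_{1/8}(\varphi^2c_\lambda)\geq0$. So $c'_\lambda=p^{6M'}\varphi^2c_\lambda$ has integral coefficients in $z$-degrees less than $a$, and defines a cycle of $(E\otimes L^{(a)})_0$. We claim that there is a saturated sublattice $\Lambda_0\subset\Lambda$ on which $e_\chi c'_\lambda$ maps to zero in $\Tor_i(E,\tS/\tJ^a)$, and whose corank is at most $\nu C^M\eta$ if $i\leq M$ and zero if $i>M$. For $i>M$ the Tor group vanishes. For $i\leq M$, Lemma \ref{lem:small} gives a linear map $\Lambda\to e_\chi N$ that provides representatives. Lift it to a free $\bbZ_p$-module of rank at most $\nu C^M\eta$ covering $e_\chi N$, and let $\Lambda_0$ be the kernel of the lift.

Let $\lambda\in\Lambda_0$. By Lemma \ref{lem:BS} there is a $b\in(E\otimes L)_0$ such that $c''=e_\chi c'_\lambda-\partial b$ involves only $z$-degrees at least $w$. Since $v_{1/8}(c'')\geq0$, we get $v_{1/2}(c'')\geq3w/8=15M'$. Hence
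\[ |G|\,p^{6M'}\varphi^2\lambda=[\pi c'']\in p^{15M'}\Lambda. \]
As $v_p(|G|)\leq v_p(M!)\leq M$, it follows that $\varphi^2\Lambda_0\subset p^{8M}\Lambda$. Therefore
\[ 8M\operatorname{rank}\Lambda_0\leq v_p\det(\varphi^2\mid\Lambda)\leq4M\operatorname{rank}\Lambda. \]
So the rank of $\Lambda$ is at most twice the corank of $\Lambda_0$. Summing over $i$ proves the theorem.
\end{proof}

\section{Cayley--Bacharach sets and auxiliary forms}\label{sec:CB}

In this section we work over $\Fbar$. Let $R=\Fbar[X_0,\ldots,X_n]$. For a finite set $Z\subset\bbP^n$, let $h_Z(t)$ be the number of conditions that it imposes on $R_t$.

\subsection{Two elementary lemmas}

\begin{lemma}\label{lem:powers}
Let $t,j\geq1$ and $D\geq jt$. If $H\subset R_t$ has codimension $h$, then $H^jR_{D-jt}$ has codimension at most $(3D/t)^{n+1}h$ in $R_D$.
\end{lemma}
\begin{proof}
Fix a monomial order. Write a monomial $X^u$ of degree $D$ as a word, with equal letters adjacent. For $1\leq a\leq j$, multiply together the letters in positions $\lceil iD/jt\rceil$, where $1\leq i\leq jt$ and $i\equiv a\pmod j$. This gives $j$ monomials $X^v$ of degree $t$ whose product divides $X^u$. Each satisfies $|v_l-u_lt/D|<1$ for all $l$.

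If $X^u$ is not a leading monomial of $H^jR_{D-jt}$, then one of these $X^v$ is not a leading monomial of $H$. There are $h$ such $v$, and each arises from at most $(2D/t+1)^{n+1}$ exponents $u$.
\end{proof}

\begin{lemma}\label{lem:span}
Suppose given a constructible family of quotients of a finite-dimensional vector space. If the quotients have dimension at most $a$ and the parameter space has dimension at most $b$, then $a+b$ general vectors span every quotient in the family.
\end{lemma}
\begin{proof}
The tuples that fail to span a given quotient have codimension greater than $b$.
\end{proof}

\subsection{Cayley--Bacharach sets}
We use the linear Kneser theorem of Mirandola and Z\'emor \cite[Theorem 3.3]{MZ}. It says that nonzero subspaces $A,A'$ of the algebra $\Fbar^k$ satisfy
\[ \dim AA'\geq\dim A+\dim A'-\dim H,\qquad H=\{h:hAA'\subset AA'\}. \]

\begin{lemma}\label{lem:CB}
Let $d\geq c$, and let $Z\subset\bbP^n$ be a set of $k\geq1$ points, none of which is separated in degree $\lfloor d/c\rfloor$. Then $k>d/c$, and $h_Z(t)\leq8ckt/d$ for all $t\geq1$.
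\end{lemma}
\begin{proof}
Put $t_0=\lfloor d/c\rfloor$. Every point is separated in degree $k-1$, which gives the first assertion. The second is trivial for $t>t_0$, so let $t\leq t_0$. Choose representatives for the points, and let $A$ be the image of $R_t$ in $\Fbar^Z$.

Suppose that $i\geq1$ and $(i+1)t\leq t_0$. The stabilizer $H$ of $A^{i+1}$ is a subalgebra, so it is spanned by the indicator functions of the parts of a partition of $Z$. No part is a single point, since that point would be separated. Hence $A$ has rank at least two on each part, and $\dim HA\geq2\dim H$. Kneser's theorem, applied to $A^i$ and $HA$, gives
\[ \dim A^{i+1}\geq\dim A^i+\tfrac12\dim HA\geq\dim A^i+\tfrac12\dim A. \]
Thus $k\geq\frac12\lfloor t_0/t\rfloor h_Z(t)$. Finally, $\lfloor t_0/t\rfloor\geq d/(4ct)$.
\end{proof}

\subsection{Auxiliary forms}
We need a linear family of ideals in which \emph{every} nonzero parameter gives a small Hilbert function. Put $\ell=6^{n+1}+1$.

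\begin{lemma}\label{lem:aux}
For all $t,m\geq1$ there is a linear map $\gamma:\Fbar^m\to R_t^{\ell}$ with the following property. For every $y\neq0$, the ideal generated by the entries of $\gamma(y)$ has codimension at most $\ell m$ in degree $2t$. One may take $\gamma=0$ if $m\geq\dim R_t$, and $\gamma$ general otherwise.
\end{lemma}
\begin{proof}
The first case holds because $\dim R_{2t}\leq2^n\dim R_t$. Assume $m<\dim R_t$.

For $\xi\in R_{2t}^*$, let $H_\xi\subset R_t$ be the kernel of the bilinear form $\xi(fg)$. Let $\Xi_h$ be the locus where this form has rank $h$. The tangent space to $\Xi_h$ at $\xi$ annihilates $H_\xi^2$; this is the usual computation for catalecticant loci \cite{IK}. So Lemma \ref{lem:powers} gives $\dim\Xi_h\leq(\ell-1)h$.

It follows that $\bigcup_{\xi\in\Xi_h}H_\xi^{\oplus\ell}$ has codimension at least $h$ in $R_t^\ell$. The union of these cones over $h>m$ therefore contains no nonzero element of a general $m$-dimensional subspace. Let $\gamma$ parameterize such a subspace. For $y\neq0$, the annihilator in $R_{2t}^*$ of the ideal of $\gamma(y)$ lies in $\bigcup_{h\leq m}\Xi_h$. Its dimension is thus at most $\ell m$.
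\end{proof}

\section{Sums over configurations}\label{sec:mobius}

\subsection{Statement}
Fix a Bertini problem. For $0\leq l\leq n$ let $A_l\subset\bbP^n$ be the cell where $X_0=\cdots=X_{l-1}=0$ and $X_l=1$. Introduce variables $T_0,\ldots,T_n$, and write $T^x=T_l^{\deg x}$ for a closed point $x\in A_l$. Let $s_x(f)$ be $1$ if $x\in\Sigma_f$ and $0$ otherwise. Off $X$ we have $s_x=u_x=0$. Writing $\mathbb E$ for the average over $f\in V$, define
\[ P(T)=\mathbb E\prod_x\bigl(1-s_x(f)T^x\bigr),\qquad\calE(T)=\prod_x(1-u_xT^x). \]
Their coefficients $P_\bk$ and $\calE_\bk$, for $\bk=(k_0,\ldots,k_n)$, lie in $\calR$. We write $k=k_0+\cdots+k_n$.

\begin{proposition}\label{prop:key}
We have $\|P_\bk\|_0\leq C^k$ and $\|\calE_\bk\|_0\leq C^k$, uniformly in $d$ and $q$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{The Euler product}
Let $p_e$ and $h_\lambda$ denote the power sums and the complete symmetric functions. The character of the degree $a$ part of a free Lie algebra is
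\[ \frac1a\sum_{e\mid a}\mu(e)p_e^{a/e}=\sum_{|\lambda|=a}c_\lambda h_\lambda, \]
with $c_\lambda\in\bbZ$ \cite[Chapter 8]{Reutenauer}. The coefficients of $p_e$ in the basis $h_\lambda$ have absolute values summing to $2^e-1$. Hence $\sum_{|\lambda|=a}|c_\lambda|\leq2^a$.

Let $B^{(\lambda)}$ be the quotient of the $|\lambda|$-fold fiber power of $B$ over $X$ by the Young subgroup $\mathfrak S_\lambda$. For every subvariety $Y\subset A_l$ we have
\begin{equation}\label{eq:PBW}
\prod_{x\in Y}(1-u_xT^x)^{-1}=\prod_\lambda Z\bigl(B^{(\lambda)}|_Y,\,(q^{-\rho}T_l)^{|\lambda|}\bigr)^{c_\lambda}.
\end{equation}
Indeed, by the Poincar\'e--Birkhoff--Witt theorem, a tensor algebra has the same character as the symmetric algebra on the free Lie algebra. Evaluating this identity on the permutation of $B_x(\Fbar)$ given by the Frobenius of $\kappa(x)$ yields the factor of \eqref{eq:PBW} at $x$. Each coefficient involves only finitely many orbits of that permutation.

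Theorem \ref{thm:hilbert}, with one block, $\delta=2c$ and the trivial bound for $\eta$, shows that $B^{(\lambda)}|_{A_l}$ has total degree at most $C^{|\lambda|}$. So $\|\calE_\bk\|_0$ is at most the coefficient of $t^k$ in $\prod_a(1-t^a)^{-C^a}$. This series has a positive radius of convergence, which proves the second bound of Proposition \ref{prop:key}.

It now suffices to prove $\|Q_\bk\|_0\leq C^k$ for the coefficients of $Q(T)=P(T)/\calE(T)$. Fix $\bk$ with $k\geq1$.

\subsection{Reduction to Cayley--Bacharach sets}
For a subvariety $Y\subset\bbP^n$, put
\begin{equation}\label{eq:QY}
Q^Y(T)=\mathbb E\prod_{x\in Y}\frac{1-s_x(f)T^x}{1-u_xT^x}=\sum_{Z\subset Y}\theta(Z)\prod_{x\in Z}\frac{T^x}{1-u_xT^x}.
\end{equation}
Here $Z$ runs over finite sets of closed points, and
\[ \theta(Z)=\mathbb E\prod_{x\in Z}\bigl(u_x-s_x(f)\bigr). \]
Thus $Q=Q^{\bbP^n}$, and $\theta(Z)=0$ unless $Z\subset X$.

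Suppose that a geometric point of $Z\subset X$, lying over $x$, is separated in degree $\lfloor d/c\rfloor$. Then so are its conjugates. By condition (b), $f(x)$ is uniformly distributed in $V_x(\kappa(x))$ and independent of the values of $f$ on $Z\setminus\{x\}$. Hence $\theta(Z)=0$. So Lemma \ref{lem:CB} applies to every nonempty $Z$ that contributes to $Q_\bk$. In particular, we may assume $k>d/c$.

By Lemma \ref{lem:span}, $(\rho+n)k$ general elements of $V$ span a subspace with the same image as $V$ in $\bigoplus_{x\in Z}V_x$, for every set $Z$ of at most $k$ geometric points of $X$. We replace $V$ by this subspace. This does not change $\theta(Z)$ for $\deg Z\leq k$, and we make no further use of condition (b) in this section.

Put $b=\dim V+\rho k$ and $N=2(b+nk)+1$, so that $N=O(k)$. Each term of \eqref{eq:QY} contributes an integer to $q^bQ_\bk$. Also, the formula $Q=P/\calE$ expresses $\bbL^bQ_\bk$ as an integral combination of classes $[Y,\chi]$ with $\dim Y\leq b+nk$. By Lemma \ref{lem:ring},
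\begin{equation}\label{eq:slopes}
\bbL^bQ_\bk\text{ is supported in slopes less than }N.
\end{equation}

\subsection{A $p$-adic partition of unity}
Put $r=\lceil\log_2d\rceil$, and for $1\leq j\leq r$ put
\[ t_j=\lceil d/2^j\rceil,\qquad m_j=\lceil32c\ell k/2^j\rceil. \]
Then $t_j\leq2d/2^j$. Since $k>d/c$, we also have $m_j=O(k/2^j)$. In particular $\sum_jjm_j=O(k)$ and $r=O(k)$. Choose linear maps $\gamma_j$ as in Lemma \ref{lem:aux} for $(t_j,m_j)$. We may assume that they are defined over $\bbF_q$.

Let $Z$ contribute to $Q_\bk$. Let $\kappa_j$ be the dimension of the space of $y_j\in\bbF_q^{m_j}$ for which $\gamma_j(y_j)$ vanishes on $Z$. By Lemma \ref{lem:CB},
\[ \kappa_j\geq m_j-\ell h_Z(t_j)\geq m_j/2. \]
In $\bbZ_p$ we have $1=\prod_j\sum_{\sigma_j\geq0}q^{\sigma_j\kappa_j}(1-q^{\kappa_j})$. Discarding terms divisible by $q^N$ gives
\begin{equation}\label{eq:unity}
1\equiv(-1)^r\sum_\sigma\prod_jq^{\sigma_j\kappa_j}(q^{\kappa_j}-1)\pmod{q^N},
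\end{equation}
where $\sigma=(\sigma_j)$ runs over the tuples with $\sum\sigma_jm_j<2N$. There are at most $2^{2N+r}\leq C^k$ such tuples, and they do not depend on $Z$.

For fixed $\sigma$, consider the parameters
\[ y=(y_j)\in\prod_j(\bbF_q^{m_j}\setminus\{0\}),\qquad y'=(y'_{j,h})\in\prod_j(\bbF_q^{m_j})^{\sigma_j}. \]
Let $Y(y,y')\subset\bbP^n$ be the common zero locus of all the $\gamma_j(y_j)$ and $\gamma_j(y'_{j,h})$. The product in \eqref{eq:unity} is the number of $(y,y')$ with $Z\subset Y(y,y')$. Inserting \eqref{eq:unity} in \eqref{eq:QY} and exchanging the sums, we obtain
\begin{equation}\label{eq:congruence}
q^bQ_\bk\equiv(-1)^rq^b\sum_\sigma\sum_{y,y'}Q_\bk^{Y(y,y')}\pmod{q^N}.
\end{equation}
This holds over every finite extension of $\bbF_q$.

We show below that for each $\sigma$ the sum over $(y,y')$ defines an element of $\calR$ of total degree at most $C^k$. This suffices. Indeed, by \eqref{eq:slopes} and Lemma \ref{lem:ring}(2), $\bbL^bQ_\bk$ is then the part of the right side of \eqref{eq:congruence} of slope less than $N$.

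\subsection{The varieties to be counted}
Fix $\sigma$. The locus $Y(y,y')$ depends only on the images of the $y_j$ in $\bbP^{m_j-1}$. Decompose these projective spaces into their standard affine cells. Since $\|(\bbL-1)^r\|_0\prod m_j\leq C^k$, we may restrict each $y_j$ to one cell.

Now expand $Q^Y(T)$ using \eqref{eq:PBW} and
\[ \prod_{x\in Y\cap A_l}(1-s_x(f)T^x)=Z(\Sigma_f\cap Y\cap A_l,T_l)^{-1}. \]
Index the resulting factors $Z(\cdot)^{\pm1}$ by \emph{types}. For each $l$ there is one type $(l,0)$, of weight $1$. For each $l$ and $\lambda$ there are $|c_\lambda|$ types $(l,\lambda)$, of weight $|\lambda|$. At most $C^a$ types have weight $a$, so at most $C^k$ multisets of types have total weight $k$.

By section \ref{sec:ring}, a multiset that contributes to $\sum_{y,y'}Q_\bk^{Y(y,y')}$ contributes a power of $\bbL$ times $\pm[\calY,\chi]$. Here $\calY$ parameterizes $(y,y',f)$ together with the following data for each member $i$ of the multiset:
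\begin{itemize}
\item for type $(l,0)$, a point $x_i\in A_l\cap Y(y,y')$ with $f(x_i)\in B_{x_i}$;
\item for a type $(l,\lambda)$, a point $x_i\in A_l\cap Y(y,y')$ and $|\lambda|$ points of $B_{x_i}$.
\end{itemize}
The group $G$ is generated by the permutations of members of the same type and by the Young subgroups $\mathfrak S_\lambda$. It remains to prove $\|[\calY,\chi]\|_0\leq C^k$.

We apply Theorem \ref{thm:hilbert}. The homogeneous coordinates of each $x_i$ and of each $y_j$ form a block, whose distinguished variable is the one that equals $1$ on the chosen cell. All the remaining coordinates, together with one new distinguished variable, form a last block. Take $\delta_\beta=\delta:=2cd$ for the blocks $x_i$, and $\delta_\beta=c$ for the others. The evident equations of $\calY$ are then multihomogeneous of size at most $2$, and are permuted by $G$. The number of variables is $M=O(k)$. So we need only find $D^0$ for which \eqref{eq:module} has $C^k$ generators.

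\subsection{The Hilbert function}
We work over $\Fbar$ and use only the equations $\gamma_j(y_j)(x_i)=0$. Let $I_j\subset\Fbar[y]\otimes R$ be the ideal generated by the entries of $\gamma_j(y_j)$, and put $I_j=0$ for $j>r$.

\begin{lemma}\label{lem:basis}
For each $v\geq1$ there are finite sets $\calB_{v,0}\subset R_{v\delta}$ and $\calB_{v,j}\subset I_j^j$, for $v\leq j\leq r$, with the following properties.
\begin{enumerate}
\item For $j\geq1$, the elements of $\calB_{v,j}$ have degree $j$ in $y_j$, degree $v\delta$ in $X_0,\ldots,X_n$, and involve no other variables.
\item $\#\calB_{v,j}\leq C^{v+j}k$ for all $j$.
\item There is a constant $C_0$ such that the $\Fbar[y]$-span of $\bigcup_j\calB_{v,j}$ contains every multihomogeneous polynomial of degree $v\delta$ in $X_0,\ldots,X_n$ and of degree at least $C_0^jk$ in each $y_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Pi=\prod_j\bbP^{m_j-1}$. For $y\in\Pi$, let $H_j(y)\subset R_{v\delta}$ be the degree $v\delta$ part of the specialization of $I_j^j$ at $y$. We claim that $H_j(y)$ has codimension at most $C^jk$ whenever $j\geq v$. For $j\leq r$ we have $2jt_j\leq2d\leq v\delta$, so Lemmas \ref{lem:aux} and \ref{lem:powers} bound the codimension by
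\[ (3v\delta/2t_j)^{n+1}\ell m_j\leq(3cj2^j)^{n+1}\ell m_j\leq C^jk. \]
For $j>r$ we have $d<2^j$, and already $\dim R_{v\delta}\leq C^j$.

By Lemma \ref{lem:span}, we can choose $\calB_{v,0}$ of size at most $C^vk$ spanning $R_{v\delta}/H_v(y)$ for all $y\in\Pi$. Next, the elements of $I_j^j$ with the degrees prescribed in (1) specialize onto $H_j(y)$ at every $y$. So we can likewise choose $\calB_{v,j}$ of size at most $C^jk$, spanning the image of $H_j(y)$ in $R_{v\delta}/H_{j+1}(y)$ for all $y$. Since $H_j=0$ for $j>r$, these sets define a surjection of vector bundles on $\Pi$,
\[ \mathcal F=\calO^{\calB_{v,0}}\oplus\bigoplus_{j=v}^r\calO_{\bbP^{m_j-1}}(-j)^{\calB_{v,j}}\longrightarrow R_{v\delta}\otimes\calO. \]

The Buchsbaum--Rim complex of this surjection is exact \cite[Theorem A2.10]{Eisenbud}. Its terms are direct sums of exterior powers of $\mathcal F$. They are therefore direct sums of line bundles $\calO(-a_1,\ldots,-a_r)$ with $0\leq a_j\leq j\,\#\calB_{v,j}\leq C_0^jk$, where $a_j=0$ for $j<v$. After twisting by a multidegree as in (3), none of the terms has higher cohomology. So the twisted map is surjective on global sections, which is (3).
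\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:key}]
Take $C_0$ to be an integer. Let $D^0$ be $\delta$ on each block $x_i$, be $C_0^jk+48M$ on the block $y_j$, and be $0$ on the last block. Consider a monomial of multidegree $D^0+D$, with $D$ round of size at most $100M$. Its degree in $x_i$ is $v_i\delta$, where $v_i\geq1$ and $\sum v_i=O(k)$.

Apply Lemma \ref{lem:basis}(3) to $x_1,x_2,\ldots$ in turn. Each time, we rewrite the product of the remaining monomial in $y$ with the monomial in $x_i$. A factor from $\calB_{v_i,j}$ lies in $J^j$ and uses up $j$ of the degree in $y_j$. As long as the indices $j$ used so far sum to less than $48M$, enough degree remains to continue. Once their sum reaches $48M$, the term vanishes modulo $J^{48M}$.

Consequently \eqref{eq:module} is spanned by products
\[ \mathfrak m\cdot\prod_ib_i(x_i),\qquad b_i\in\calB_{v_i,j_i},\quad\sum_i(v_i+j_i)=O(k). \]
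Here $\mathfrak m$ is a monomial of degree at most $C^jk$ in each $y_j$ and of degree $O(k)$ in the last block. Since $m_j\geq k/2^j$, the number of such monomials is at most
\[ C^k\prod_j\binom{C^jk+m_j}{m_j}\leq C^{\,k+\sum_jjm_j}\leq C^k. \]

The $G$-orbit of $\prod_ib_i(x_i)$ is determined by the multiset of pairs $(\text{type of }i,\,b_i)$. Give such a pair the weight $a+v_i+j_i$, where $a$ is the weight of the type. There is a constant $C_1\geq1$ such that at most $C_1^wk$ pairs have weight $w$, and the multiset has total weight $O(k)$. With $t=1/(2C_1)$, the number of these multisets is at most
\[ t^{-O(k)}\prod_{w\geq1}(1-t^w)^{-C_1^wk}\leq C^k. \]
So \eqref{eq:module} has $C^k$ generators over $\Fbar[G]$, and Theorem \ref{thm:hilbert} gives $\|[\calY,\chi]\|_0\leq C^k$.
\end{proof}

\section{Inclusion-exclusion}\label{sec:sieve}

We now prove Theorem \ref{thmB}. As in \cite{VW, BH}, we truncate an inclusion-exclusion formula and bound the dimension of the error. To deal with those $f$ for which $\Sigma_f$ is infinite, we truncate at a different level on each cell $A_l$.

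\subsection{Sections with many isolated bad points}
For $K\geq1$, let $V_{l,K}\subset V$ be the constructible set of $f$ such that $\Sigma_f$ misses $A_{l+1},\ldots,A_n$ and has more than $K$ geometric points in $A_l$. Whenever $\Sigma_f$ misses these later cells, $\Sigma_f\cap A_l$ is both projective and affine, hence finite.

\begin{lemma}\label{lem:codim}
The codimension of $V_{l,K}$ in $V$ is at least $K/C_2$, where $C_2=(12nc^2)^{n+1}$.
\end{lemma}
\begin{proof}
For $f\in V_{l,K}$, the finite set $\Sigma=\Sigma_f\cap A_l$ is cut out in $\bbP^n$ by forms of degree $2cd$. It lies in a finite complete intersection of $n$ such forms, so it imposes independent conditions in degree $2ncd$. Put $t=\lfloor d/c\rfloor\geq d/2c$. Lemma \ref{lem:powers} with $j=1$ gives $\#\Sigma\leq C_2h_\Sigma(t)$.

So $\Sigma$ contains a set $Z$ of $h=\lceil K/C_2\rceil$ points imposing independent conditions in degree $t$. For any such $Z\subset X$, condition (b) shows that $V\to\bigoplus_{x\in Z}V_x$ is surjective. The pairs $(Z,f)$ with $Z$ of this kind and $Z\subset\Sigma_f$ thus form a family of dimension at most
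\[ h\dim B+\dim V-h\rho\leq\dim V-h.\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
Fix $w\geq0$. Put $K_l=A^{l+1}(w+1)$, where $A=(2n+1)C_2$. Then
\begin{equation}\label{eq:levels}
K_l/C_2-n(K_0+\cdots+K_{l-1})\geq w+1.
\end{equation}
Define
\[ \beta_l(f)=\sum_{\substack{Z\subset\Sigma_f\cap A_l\\ \deg Z\leq K_l}}\mu(Z),\qquad\beta(f)=\prod_{l=0}^n\beta_l(f). \]
Then $\mathbb E\,\beta=\sum P_\bk$, summed over the box where $k_l\leq K_l$ for all $l$.

If $f\in U$, then $\beta(f)=1$. Otherwise, let $l$ be the largest index with $\Sigma_f\cap A_l\neq\emptyset$. If this intersection has at most $K_l$ geometric points, then $\beta_l(f)=0$. If not, then $f\in V_{l,K_l}$.

The sum of $\beta$ over $V_{l,K_l}$ is a signed count of tuples $(f,Z_0,\ldots,Z_l)$. For given $f$ there are finitely many choices of $Z_l$. So these tuples form families of dimension at most
\[ \dim V_{l,K_l}+n(K_0+\cdots+K_{l-1})\leq\dim V-w-1, \]
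by Lemma \ref{lem:codim} and \eqref{eq:levels}. By Lemma \ref{lem:ring}, the classes $[U]/[V]$ and $\mathbb E\,\beta$ have the same terms with $|\alpha|\geq q^{-w}$. Since $\sum K_l=O(w+1)$, Proposition \ref{prop:key} gives $\|\mathbb E\,\beta\|_0\leq C^{w+1}$.

The terms of $\calE$ with $|\alpha|\geq q^{-w}$ come from the $\calE_\bk$ with $k\leq w$, so they satisfy the same bound. All of these $\bk$ lie in the box. If $\sum K_l\leq d/c$, then condition (b) gives $P_\bk=\calE_\bk$ throughout the box. This proves (1).

Now fix $C$ as in (1), and let $q\geq2C$. For either $[U]/[V]$ or $\calE$, group the terms according to the intervals $q^{-i-1}\leq|\alpha|<q^{-i}$. This gives
\[ \sum_{|\alpha|<q^{-w}}|n_\alpha||\alpha|\leq\sum_{i\geq w}C^{i+2}q^{-i}\leq2C^2(C/q)^w. \]
Hence $\|\calE\|_H$ is finite. Taking $w=\lfloor d/C\rfloor-1$ proves (2).\qed

\section{Applications}\label{sec:applications}

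\subsection{Smooth complete intersections}
Let $X\subset\bbP^n_{\bbF_q}$ be smooth of pure dimension $m\geq1$, cut out as a scheme by forms of degree at most $\delta$. Let $1\leq s\leq m$. Let $V_d^{(s)}$ be the space of $s$-tuples of forms of degree $d$. Let $U_d^{(s)}$ be the open set of tuples whose differentials on $X$ are independent at all their common zeroes in $X$. The following refines both the arithmetic result of \cite{BK} and the motivic result of \cite[\S10.2]{BH}, for equal degrees and at the level of zeta functions.

\begin{corollary}\label{cor:ci}
There is a $q_0$, depending only on $n$ and $\delta$, such that the following holds for $q\geq q_0$. The Euler product $\calE$ with local terms
\[ u_x=q_x^{-s}\Bigl(1-\prod_{j=0}^{s-1}(1-q_x^{j-m})\Bigr),\qquad q_x=\#\kappa(x),\quad x\in X, \]
is a Hadamard function, and $[U_d^{(s)}]/[V_d^{(s)}]$ converges to it exponentially fast in the Hadamard norm.
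\end{corollary}
\begin{proof}
We define a Bertini problem on $\bbP^n$. Identify $(f_1,\ldots,f_s)$ with the tuple of forms $f_i$ and $X_a\,\partial f_i/\partial X_{a'}$, padded with zeroes. Write $b_i$ and $b_{i,a,a'}$ for the corresponding coordinates. Then $V_x$ is the space of $1$-jets at $x$, of dimension $\rho=s(n+1)$. It is cut out by the vanishing of the padding coordinates and by
\[ X_{a''}b_{i,a,a'}=X_ab_{i,a'',a'},\qquad\sum_ab_{i,a,a}=d\,b_i. \]

Define $B$ by these equations, the equations of $X$, the equations $b_i=0$, and the following rank condition. The vectors $(b_{i,a,a'})_{a'}$, together with the gradients of the equations of $X$, must span a space of dimension less than $n-m+s$. All these equations are bihomogeneous, with degrees bounded in terms of $n$ and $\delta$.

For $x\in X$, the fiber $B_x$ consists of the jets with zero values and dependent differentials on $X$. It has codimension $s+(m-s+1)=m+1$ in $V_x$. This gives condition (a) and the formula for $u_x$. For (b), take $c\geq4$ and use multiples of the square of a separating form. The complexity $c$ depends only on $n$ and $\delta$, and $\calE$ does not depend on $d$. So Theorem \ref{thmB} applies.
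\end{proof}

\subsection{Smooth hypersurface sections}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $u_x=\#\kappa(x)^{-(\dim X+1)}$ for all $x\in X$, then comparing ghost coordinates shows that $\sum\calE_kT^k$ is inverse to $\sum[\Sym^kX]\bbL^{-k(\dim X+1)}T^k$. So in that case $\calE=\zeta_X^{\Kap}(\dim X+1)^{-1}$.

For $\calL=\calO(1)$, the theorem is now the case $s=1$ of Corollary \ref{cor:ci}. Indeed, for large $d$ the forms of degree $d$ surject onto $H^0(X,\calO(d))$, so the two probabilities agree.

For general $\calL$, choose $a\geq2$ such that $\calL^{a'}$ is very ample for all $a'\geq a$, and embed $X$ in $\bbP^n$ by $\calO(1)=\calL^a$. Let $\calP$ be the bundle of $1$-jets of $\calL^d$. The bundle $\calP^*\otimes\calL^d$ is an extension of the tangent bundle by $\calO_X$. So there is a $b$, independent of $d$, such that its twist by $\calO(b)$ is generated by a bounded number of sections.

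For large $d$ we can write $\calL^{-d}(d-b)=\calL^{a'}(e)$, with $a\leq a'<2a$ and $e\geq0$. This line bundle is generated by the products of a basis of $H^0(X,\calL^{a'})$ with $X_0^e,\ldots,X_n^e$. Hence $\calP^*(d)$ is generated by a bounded number of sections. Equivalently, $\calP$ is a subbundle of $\calO_X(d)^c$, with $c$ independent of $d$. Enlarge $c$ so that it is at least $4a$, at least $n$, and at least the degrees of a set of equations for $X$.

For large $d$, the $1$-jet map $V_d\to H^0(X,\calO(d))^c$ lifts to an injective linear map into the $c$-tuples of forms of degree $d$. Let $V$ be its image, and let $B=X\times\{0\}$. Then $U=U_d$, and condition (a) holds with $\rho=\dim X+1$. For (b), let $F$ be a separating form of degree $t=\lfloor d/c\rfloor$, and use the sections $F^2g$ with $g\in H^0(X,\calL^{d-2at})$. Since $d-2at\geq d/2$, these realize every $1$-jet at $x$ once $d$ is large.

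We have obtained Bertini problems of a fixed complexity, with $u_x=\#\kappa(x)^{-(\dim X+1)}$. The complexity is unchanged by extension of the ground field. Theorem \ref{thmB} now gives the result with $q_0=2C$.
\end{proof}

\end{document}
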